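\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{algorithm}{Algorithm}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\var}{var}
\newcommand{\se}{\mathrm{se}}
\newcommand{\e}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{\bf The Limit Experiment and Optimal Inference\\ in Panels with Weak Factors}
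\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine how accurately a regression coefficient can be learned in a large panel with at most $R$ interactive fixed effects of unknown strength. The errors are independent across units, with unknown heteroskedasticity and serial correlation. The problem reduces to a single Gaussian experiment, in which the factors enter only through the power sums of $R$ points in the complex unit disc. No panel procedure can outperform the rules of this experiment, and every such rule can be implemented, uniformly over all factor strengths and for any relative growth of $N$ and $T$. This yields the exact asymptotic minimax risk and the shortest uniformly valid confidence intervals. With one possibly weak factor, the optimal $95\%$ half-length lies between $2.44$ and $2.47$ standard errors. With many, it is $\pi/4$ standard errors per factor.
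\end{abstract}

\section{Introduction}

This paper is about the panel regression
\begin{equation}\label{eq:intro}
Y_{it}=X_{it}\beta+\sum_{k=1}^K Z_{k,it}\delta_k+\Gamma_{it}+U_{it},
\qquad \Gamma_{it}=\sum_{r=1}^R\lambda_{ir}f_{tr},
\end{equation}
with $N$ units and $T$ periods, both large. The target is $\beta$. The loadings and factors are unknown and may be related to the regressors in any way.

The standard theory (Bai, 2009) needs the factors to be strong. Armstrong, Weidner and Zeleneev (2025), henceforth AWZ, showed that conventional confidence intervals (CIs) can fail completely when they are not. They also gave a bias-aware CI that is valid at every factor strength. That interval is wide. Its simulated rejection rates round to zero, and AWZ leave open how much of the width is necessary. Behind this lies a more basic question. With strong factors, inference on $\beta$ reduces to observing one normal variable. What takes its place when factors may be weak? Without an answer there is no efficiency bound against which a robust procedure can be judged.

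We show that the answer is the experiment in which one observes
\begin{equation}\label{eq:limit}
p_1=h+\sum_{r=1}^R\theta_r+\zeta_1,\qquad
p_k=\sum_{r=1}^R\theta_r^k+\sqrt k\,\zeta_k\quad(k=2,3,\ldots).
\end{equation}
Here the $\zeta_k$ are independent standard normal variables and $h$ is $\beta$ measured in standard errors. The nuisance parameters $\theta_1,\ldots,\theta_R$ are complex numbers of modulus less than one, with the non-real ones in conjugate pairs. The first observation is the least squares estimate, and $\sum_r\theta_r$ is its omitted variable bias. The other observations are traces of powers of the regressor--residual cross-product matrix. They carry all the information about the bias that can be used robustly.

The reduction holds in both directions. Theorem~\ref{thm:upper} constructs statistics whose distribution approaches \eqref{eq:limit} in total variation, uniformly over all matrices $\Gamma$ of rank at most $R$ and over a nonparametric class of errors. Theorem~\ref{thm:lower} constructs mixtures of panel models whose likelihood ratios converge to those of \eqref{eq:limit}. Minimax estimation and shortest-interval problems in the panel therefore have exactly the values that they have in \eqref{eq:limit} (Theorem~\ref{thm:minimax}). These values do not depend on $N/T$ or on the spectrum of the regressor, within the class of designs that we consider. Strong factors cost nothing (Theorem~\ref{thm:strong}).

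The experiment is simple enough to give numbers (Theorem~\ref{thm:values}). With one possibly weak factor, the shortest valid $95\%$ CI has a half-length between $2.44$ and $2.47$ standard errors. An oracle who knows $\Gamma$ needs $1.96$, and the AWZ interval uses at least $5.96$. For large $R$ the optimal half-length is $(\pi/4+o(1))R$ standard errors.

\bigskip
\noindent{\bf Related literature}

\noindent
Pesaran (2006), Bai (2009) and Moon and Weidner (2015) develop the strong factor theory. Under weak factors, Zhu (2019) obtains the rate $\sqrt{NT}$ with i.i.d.\ normal errors and a factor model for $X$. He also shows that a robust CI cannot match the strong factor CI. Chetverikov and Manresa (2022) and AWZ obtain the rate $\min\{N,T\}$ with more general errors. Freeman (2026) notes that the AWZ interval has no power against $1/\sqrt{NT}$ alternatives when $N$ and $T$ grow at different rates. Chamberlain and Moreira (2009) study minimax rules in a related Gaussian model, with a prior on part of the nuisance parameter. We know of no earlier limit experiment or exact efficiency bound for $\beta$ under weak factors. The program that we follow is the one carried out for weak instruments by Staiger and Stock (1997) and Andrews, Moreira and Stock (2006).

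Several of our tools have precedents. The preliminary estimator combines the projection of Higgins (2021) with the nuclear norm argument of AWZ. Onatski, Moreira and Hallin (2013) showed that likelihood ratios for undetectable covariance spikes are asymptotically linear in spectral statistics; El Alaoui and Jordan (2018) study the rectangular spiked model. Those are detection problems with no regression parameter. The unit circle as the threshold for outliers of a non-symmetric random matrix appears in Tao (2013). Bordenave, Chafa\"i and Garc\'ia-Zelada (2022) find the limit of the traces and of the characteristic polynomial for i.i.d.\ entries, and Hachem and Louvaris (2025) consider variance profiles. We use the tightness argument of the former paper, and we prove a trace limit theorem that allows dependence within rows. Section~\ref{sec:values} uses the two-point method of Donoho (1994) and moment matching in the manner of Cai and Low (2011).

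Section~\ref{sec:setup} sets up the model and the limit experiment, and Section~\ref{sec:impl} defines the statistics. Section~\ref{sec:results} states the main theorems. Section~\ref{sec:values} evaluates the bounds. All proofs are in the appendix.

\section{Construction of the limit experiment}\label{sec:setup}

\subsection{Setup}

For a matrix $M$, let $s_j(M)$ be its $j$th singular value, $\|M\|=s_1(M)$, and $[M]_r$ its best approximation of rank at most $r$. The Frobenius norm and inner product are $\|\cdot\|_F$ and $\langle\cdot,\cdot\rangle$. The Euclidean norm is $|\cdot|$. Limits are taken as $n:=\min\{N,T\}\to\infty$.

We write the model in a slightly enlarged form,
\begin{equation}\label{eq:model}
Y=X\beta+Z\cdot\delta+\Gamma_0+\Gamma+U,\qquad \rank(\Gamma)\le R,\qquad
\Gamma_0=\Lambda_0B_1'+B_2F_0',
\end{equation}
where $Z\cdot\delta=\sum_kZ_k\delta_k$. The matrices $\Lambda_0\in\mathbb R^{N\times q}$ and $F_0\in\mathbb R^{T\times q}$ are known, and $B_1,B_2$ are unrestricted. The term $\Gamma_0$ can hold additive effects, unit-specific trends, or effects along the leading principal components of the regressors. Model \eqref{eq:intro} is the case $q=0$. The integers $K,q,R$ are fixed. Everything except $U$ is non-random; the random case follows by conditioning.

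We project each regressor off $\Lambda_0$ on the left and off $F_0$ on the right. This changes only $B_1$ and $B_2$, and from now on $X$ and $Z_k$ denote the projected regressors. Let $\cL$ be their linear span. Let $\Pi_1$ and $\Pi_2$ be the orthogonal projections on the sum of their column spaces and on the sum of their row spaces. Both have rank at most $(K+1)n$, and $\Pi_1\Gamma_0\Pi_2=0$. Let $X^\perp$ be the residual from the regression of $X$ on $Z_1,\ldots,Z_K$, and put
\[
A=X^\perp/\|X^\perp\|_F .
\]
We write $a_i'$ and $U_i'$ for the rows of $A$ and $U$, and set $w_i=|a_i|^2$ and $\Sigma_i=\var(U_i)$. If $\Gamma$ were known and $\Sigma_i=\sigma^2I$, least squares would have standard error
\[
\se_0=\sigma/\|X^\perp\|_F .
\]

\subsection{The Gaussian experiment}

Let $\cC_R$ be the set of multisets $\theta=\{\theta_1,\ldots,\theta_R\}$ of complex numbers that are closed under conjugation. We call the $\theta_r$ \emph{roots}. Let $\cD_R\subset\cC_R$ consist of those $\theta$ whose roots all satisfy $|\theta_r|<1$. The power sums $m_k(\theta)=\sum_r\theta_r^k$ are real. Adding zero roots embeds $\cD_r$ in $\cD_R$ for $r\le R$.

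\begin{definition}
For $h\in\mathbb R$ and $\theta\in\cD_R$, let $\Q_{h,\theta}$ be the law of the sequence $p$ in \eqref{eq:limit}. A \emph{rule} is a real-valued, possibly randomized, function $\psi(p)$. For a loss function $\ell$ and $\alpha\in(0,1/2)$, define
\begin{align*}
\mathcal R_R(\ell)&=\inf_\psi\ \sup_{h\in\mathbb R,\,\theta\in\cD_R}\e_{h,\theta}\,\ell(\psi(p)-h),\\
\chi_R(\alpha)&=\inf\Big\{c:\ \sup_{h\in\mathbb R,\,\theta\in\cD_R}\Q_{h,\theta}(|\psi(p)-h|>c)\le\alpha\ \text{ for some rule }\psi\Big\}.
\end{align*}
\end{definition}

With no factors, $\chi_0(\alpha)$ is the usual normal quantile $z_{1-\alpha/2}$.

\subsection{Why traces appear}

Two heuristics explain \eqref{eq:limit}. Take $\sigma=1$. The trace of $A'Y$ is the least squares estimate in standard error units. The matrix $A'\Gamma$ has at most $R$ nonzero eigenvalues $\theta_r$, and $\tr(A'Y)^k$ is close to $m_k(\theta)+\tr(A'U)^k$ for $k\ge2$. The last term is approximately normal with variance $k$. A root outside the unit circle has exponentially growing powers, so it can be estimated and subtracted. Roots inside the circle remain.

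The second heuristic shows why no other statistic helps. Let $R=1$, and let $\phi$ denote the standard normal density in any dimension. For a fixed $g\in\mathbb R^T$, the function $\phi(Y)\phi(\mu-Yg)$ is the joint density of the loadings $\mu\in\mathbb R^N$ and the data in a one-factor model with serially correlated errors. Now tie the factor to the loadings through the regressor, by setting $g=\theta A'\mu$. The loadings can then be integrated out exactly:
\[
\int\phi(\mu-\theta YA'\mu)\,d\mu=\frac1{|\det(I-\theta A'Y)|}.
\]
The likelihood ratio thus depends on the data only through the eigenvalues of $A'Y$. The implied prior on $\mu$ is improper, and Section~\ref{app:lower} shows that a truncation repairs this.

\section{Implementation}\label{sec:impl}

The following algorithm turns the panel into an approximate draw from \eqref{eq:limit}. Let $V$ be the $N\times N$ matrix with entries $V_{ij}=a_j'\Sigma_ia_j$, and let $v_k=\tr V^k$. In particular, $v_1=\var\langle A,U\rangle$. For odd $k$ we read $v_{k/2}$ and $\hat v_{k/2}$ as zero. All auxiliary draws are independent of each other and of the data, and $\zeta_k',\zeta_k''$ are standard normal.

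\begin{algorithm}\label{alg}\mbox{}
\begin{description}
\item[Input] The data, the bound $R$, a number $\varepsilon\in(0,1)$, and the integers $J_0<J$ of Lemma~\ref{lem:roots}, which depend only on $R$ and $\varepsilon$.
\item[Output] An estimate $\hat\beta^*$, a standard error $\widehat\se$, an integer $\hat R\le R$, and a sequence $p_2^*,p_3^*,\ldots$
\end{description}
\begin{enumerate}
\item Put $\bar Y=\Pi_1Y\Pi_2$, and let $\hat L_0$ minimize $s_{R+1}(\bar Y-L)$ over $L\in\cL$. Regress $\bar Y-[\bar Y-\hat L_0]_R$ on $X,Z_1,\ldots,Z_K$. Let $\hat L$ be the fitted value and $\hat\beta_{\rm pre}$ the coefficient on $X$. Put $E=\bar Y-\hat L$.

\item Draw $\nu$ uniformly from $[1/3,2/3]$ and put $\tau=\exp\{(\log n)^\nu\}$. Let $\hat r$ be the number of $j\le R$ with $s_j(E)>\tau\sqrt n$. Set $\hat R=R-\hat r$ and
\[
S_k=\tr\big[\{A'(E-[E]_{\hat r})\}^k\big],\qquad k\le J.
\]

\item Put $E_w=\diag(|a_i|)\,(Y-\hat L)\Pi_2$. Write the $i$th row of $E_w-[E_w]_{R+q}$ as $|a_i|\hat u_i'$, with $\hat u_i=0$ if $a_i=0$. Set
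\[
\hat V_{ij}=\min\{(\hat u_i'a_j)^2,\ w_j\log^2n\},\qquad \hat v_k=\tr\hat V^k,\qquad
\hat\sigma^2=(1+\varepsilon)\max_{k\le J}\hat v_k^{1/k}.
\]

\item For $k\le J$, compute
\[
\hat p_k=\hat\sigma^{-k}(S_k-\hat v_{k/2})+\{k(1-\hat v_k/\hat\sigma^{2k})\}^{1/2}\zeta_k' .
\]

\item Let $\hat\theta\in\cC_{\hat R}$ minimize $\max_{J-2R<k\le J}|\hat p_k-m_k(\theta)|$ to within $1$, as a function of these $2R$ coordinates. Cut $(1,1+\varepsilon/2)$ into $\lceil 2R/\varepsilon\rceil$ equal open intervals. Draw one of them, $(r_-,r_+)$, uniformly, and let $r_0$ be its midpoint. For $k\le J_0$ set
\[
p_k^*=(1+\varepsilon)^{-k}\Big(\hat p_k-\sum_{|\hat\theta_r|>r_0}\hat\theta_r^k\Big)+\{k(1-(1+\varepsilon)^{-2k})\}^{1/2}\zeta_k'' ,
\]
and for $k>J_0$ set $p_k^*=\sqrt k\,\zeta_k''$.

\item Set $\widehat\se=(1+\varepsilon)\hat\sigma/\|X^\perp\|_F$ and $\hat\beta^*=\hat\beta_{\rm pre}+\widehat\se\,p_1^*$.
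\end{enumerate}
\end{algorithm}

Now take rules $\psi_0,\ldots,\psi_R$, where $\psi_r$ is designed for the experiment with $r$ roots. Draw $\omega$ uniformly from $[-n,n]$. The corresponding panel estimator is
\begin{equation}\label{eq:est}
\hat\beta=\hat\beta^*+\widehat\se\,\{\psi_{\hat R}(\omega,p_2^*,p_3^*,\ldots)-\omega\}.
\end{equation}
The draw $\omega$ cancels if the rule is translation equivariant in $p_1$, as all rules in Section~\ref{sec:values} are.

\begin{remark}[Tuning]
The algorithm is built to prove that the bound can be attained. Its thresholds are random so that, with high probability, no factor lies close to them. The approximation errors that we establish decay slowly, and we make no claim about these tuning choices in small samples.
\end{remark}

\section{Asymptotic results}\label{sec:results}

\subsection{Conditions}

The constants $\kappa$ and $0<\underline\sigma<\sigma\le\bar\sigma$ are fixed.

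\begin{assumption}[Regressors]\label{ass:X}
The matrices $X,Z_1,\ldots,Z_K$ are linearly independent, and $\|D\|\le\kappa n^{-1/2}\|D\|_F$ for every $D\in\cL$.
\end{assumption}

\begin{assumption}[Errors]\label{ass:U}
The rows $U_i$ are independent, $\e\exp(x'U_i)\le\exp(\bar\sigma^2|x|^2/2)$ for all $x\in\mathbb R^T$, and $v_1\ge\underline\sigma^2$.
\end{assumption}

Assumption~\ref{ass:X} says that no strong factor remains in the regressors after the projection. For an example, let $K=0$ and let the raw regressor be $H+\Xi$, with $\rank(H)\le q$, $\|\Xi\|^2=O(\max\{N,T\})$ and $\|\Xi\|_F^2\asymp NT$. Take $\Lambda_0$ and $F_0$ to be its leading $q$ singular vectors. Then $\|X\|\le\|\Xi\|$ and $\|X\|_F^2\ge\|\Xi\|_F^2-2q\|\Xi\|^2$. So the assumption holds and $\se_0\asymp(NT)^{-1/2}$. Assumption~\ref{ass:U} implies $\e U_i=0$ and $\Sigma_i\preceq\bar\sigma^2I$. It lets each unit have its own distribution and its own pattern of serial correlation.

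Let $\cP$ be the set of all values of $(\beta,\delta,\Gamma_0,\Gamma)$ in \eqref{eq:model}, paired with all error laws that satisfy Assumption~\ref{ass:U}. Nothing is assumed about $\Gamma$ apart from its rank. Let $\cP_\sigma\subset\cP$ be the subset on which $\Sigma_i\preceq\sigma^2I$ for all $i$. Assumption~\ref{ass:X} is maintained throughout.

\subsection{General results}

The first theorem says that the panel contains at least the information in \eqref{eq:limit}.

\begin{theorem}\label{thm:upper}
Run Algorithm~\ref{alg} with $\varepsilon=\varepsilon_n\to0$ slowly enough.
\begin{enumerate}[(i)]
\item For each $P\in\cP$ there is a random pair $(r,\theta)$, with $r\le R$ and $\theta\in\cD_r$, that has the following property. If $p\sim\Q_{0,\theta}$ given $(r,\theta)$, then the total variation distance between the laws of
\[
\Big(\hat R,\ \frac{\hat\beta^*-\beta}{\widehat\se},\ p_2^*,\ p_3^*,\ldots\Big)
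\qquad\text{and}\qquad (r,p_1,p_2,p_3,\ldots)
\]
tends to zero uniformly over $\cP$.
\item Uniformly over $\cP_\sigma$, $\widehat\se\le(1+o_P(1))\,\se_0$. If the $\Sigma_i$ are proportional to each other, then $\widehat\se=(1+o_P(1))\sqrt{v_1}/\|X^\perp\|_F$, the standard deviation of least squares with known $\Gamma$.
\end{enumerate}
\end{theorem}

The second theorem says that, in the worst case, the panel contains no more. Let $P_{0,0}$ be the model in which the $Y_{it}$ are i.i.d.\ $N(0,\sigma^2)$, and put
\[
\zeta_{n,k}=k^{-1/2}\big\{\tr(A'Y/\sigma)^k-\ind\{k\text{ even}\}\big\}.
\]

\begin{theorem}\label{thm:lower}
Fix $h\in\mathbb R$ and $\theta\in\cD_R$, and put $b_k=h\ind\{k=1\}+m_k(\theta)$. For large $n$ there is a mixture $P_{h,\theta}$ of Gaussian members of $\cP_\sigma$, all with $\beta=h\,\se_0$, such that
\begin{equation}\label{eq:lan}
\log\frac{dP_{h,\theta}}{dP_{0,0}}=\sum_{k=1}^m\Big(\frac{b_k\zeta_{n,k}}{\sqrt k}-\frac{b_k^2}{2k}\Big)+\Delta_{n,m},
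\qquad \lim_{m\to\infty}\limsup_{n\to\infty}P_{0,0}(|\Delta_{n,m}|>\eta)=0
\end{equation}
for every $\eta>0$. Under $P_{0,0}$, the $\zeta_{n,k}$ converge jointly to independent standard normals. Hence each $P_{h,\theta}$ is contiguous to $P_{0,0}$, and the experiments $(P_{h,\theta})$ converge to $(\Q_{h,\theta})$ in the sense of Le Cam.
\end{theorem}

Together these results give the efficiency bounds and procedures that attain them.

\begin{theorem}\label{thm:minimax}\mbox{}
\begin{enumerate}[(i)]
\item Let $\ell(x)$ be a bounded, continuous, nondecreasing function of $|x|$. Then
\[
\lim_{n\to\infty}\ \inf_{\tilde\beta}\ \sup_{P\in\cP_\sigma}\e_P\,\ell\Big(\frac{\tilde\beta-\beta}{\se_0}\Big)=\mathcal R_R(\ell),
\]
where the infimum is over all, possibly randomized, estimators. An estimator of the form \eqref{eq:est} attains the limit.
\item There is an estimator of the form \eqref{eq:est} with
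\[
\liminf_{n\to\infty}\ \inf_{P\in\cP}P\Big(|\hat\beta-\beta|\le\{\chi_{\hat R}(\alpha)+1/n\}\,\widehat\se\Big)\ge1-\alpha .
\]
\item Suppose that a CI has asymptotic coverage at least $1-\alpha$ uniformly over $\cP_\sigma$. If its length is at most $2c\,\se_0$ with probability approaching one under $P_{0,0}$, then $c\ge\chi_R(\alpha)$.
\end{enumerate}
\end{theorem}

The length condition in (iii) is imposed at a single model, which has no factors and i.i.d.\ normal errors. Since $\chi_{\hat R}\le\chi_R$, the interval in (ii) meets the bound at that model and everywhere else in $\cP_\sigma$. It does not use $\sigma$.

\subsection{Strong factor case}

The interval in Theorem~\ref{thm:minimax}(ii) pays only for the factors that are not strong, and the amount it pays is again optimal.

\begin{theorem}\label{thm:strong}
Fix $R_s\le R$ and $\eta>0$. If $s_{R_s}(\Pi_1\Gamma\Pi_2)\ge n^{1/2+\eta}$, then $\hat R\le R-R_s$ with probability approaching one, uniformly. Conversely, let $\Gamma^*$ be any sequence of matrices of rank $R_s$. If $P_{0,0}$ is replaced in Theorem~\ref{thm:minimax}(iii) by the model $Y=\Gamma^*+U$ with i.i.d.\ $N(0,\sigma^2)$ errors, then $c\ge\chi_{R-R_s}(\alpha)$.
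\end{theorem}

When all $R$ factors are strong, the critical value is the usual $z_{1-\alpha/2}$.

\subsection{Comparison to other results in the literature}

Suppose that $q=0$ and that the errors are i.i.d.\ with variance $\sigma^2$. AWZ use weights $A^*$ with $\|A^*\|_F\ge1/\|X^\perp\|_F$. They widen the normal interval by a bias bound that is asymptotically at least $2R\|U\|\|A^*\|$. Now $\|U\|\sim\sigma(\sqrt N+\sqrt T)$ and $\|A^*\|\ge\|A^*\|_F/\sqrt n$. Their half-length in units of $\se_0$ is therefore asymptotically at least
\[
z_{1-\alpha/2}+2R\Big(1+\sqrt{\max\{N,T\}/\min\{N,T\}}\Big)\ \ge\ z_{1-\alpha/2}+4R .
\]
The optimal value $\chi_R(\alpha)$ does not grow with the aspect ratio. Their Remark 4.1 conjectures that only the weak factors should enter the bias bound for their estimator. Theorem~\ref{thm:strong} establishes the corresponding property for the optimal interval.

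\begin{remark}[Scope]
We require sub-Gaussian errors, whereas the AWZ coverage theorem uses fourth moments and high-level conditions on the singular values of $U$. Our lower bound uses two features of the model. The first is unknown serial correlation: the least favorable errors have a common covariance matrix that differs from $\sigma^2I$ by a matrix of rank at most $R$. The second, when $q>0$, is that $\Gamma_0$ is unrestricted. If the errors are known to be i.i.d., or $\Gamma_0$ is known to vanish, the interval of Theorem~\ref{thm:minimax}(ii) remains valid, but we do not claim that it remains shortest.
\end{remark}

\section{Numerical values}\label{sec:values}

The limit experiment has a convenient family of linear rules. Let $f(z)=\sum_{k\ge1}c_kz^k$ have real coefficients, with $c_1=1$ and $\sum_kkc_k^2<\infty$. Then
\begin{equation}\label{eq:linear}
\psi_f(p)=\sum_kc_kp_k\ \sim\ N\Big(h+\sum_r\operatorname{Re}f(\theta_r),\ \sum_kkc_k^2\Big).
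\end{equation}
The choice $f(z)=z$ ignores the higher traces. Other choices trade variance for bias.

\begin{theorem}\label{thm:values}\mbox{}
\begin{enumerate}[(i)]
\item $2.44\le\chi_1(0.05)\le2.47$. The upper bound is achieved by $\psi_f$ with
\[
f(z)=z-\frac{9}{16\theta_0}\{\artanh(\theta_0z)-\theta_0z\},\qquad \theta_0=\sqrt{0.8}.
\]
\item For every $\alpha\in(0,1/2)$, $\chi_R(\alpha)/R\to\pi/4$ as $R\to\infty$. The limit is achieved by $\psi_f$ with $f(z)=\rho^{-1}\arctan(\rho z)$ and $\rho=R/(R+1)$.
\end{enumerate}
\end{theorem}

Full robustness to one weak factor therefore lengthens the oracle $95\%$ interval by about one quarter.

\appendix
\section{Proofs}

Section~\ref{app:clt} proves a limit theorem for traces, which is used in both directions of the reduction. The remaining sections prove the theorems in order.

\medskip
\noindent{\bf Notation} Put $s=\kappa/\sqrt n$. Assumption~\ref{ass:X} forces $\kappa\ge1$. We have $\|A\|\le s$, $w_i\le s^2$ and $\sum_iw_i=1$. Constants $C$ may depend on $K,q,R,\kappa,\underline\sigma,\bar\sigma$ and on fixed exponents. All $O_P$ and $o_P$ statements are uniform over $\cP$. We write $\xi\prec b$, or $\xi=O_\prec(b)$, if $(\e|\xi|^p)^{1/p}\le C_pb$ for every $p\ge1$. Such bounds can be added, and they can be multiplied by H\"older's inequality. By Burkholder's inequality, martingale differences $\xi_i\prec b_i$ satisfy $\sum_i\xi_i\prec(\sum_ib_i^2)^{1/2}$. We also use the standard inequality
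\begin{equation}\label{eq:pca}
\|[M+G]_r-M\|\le2\|G\|\qquad\text{if }\rank(M)\le r .
\end{equation}

\subsection{A limit theorem for traces}\label{app:clt}

\begin{lemma}\label{lem:norm}
If $B$ is non-random with $N$ columns, $\|B\|_F\le1$ and $\|B\|\le s$, then $\|BU\Pi_2\|\prec1$. In particular, $\|\Pi_1U\Pi_2\|\prec\sqrt n$.
\end{lemma}

\begin{proof}
Let $y$ be a unit vector, $g$ an independent standard normal vector, and $t=1/(4\bar\sigma^2s^2)$. Then
\[
\e e^{t|BUy|^2}=\e e^{\sqrt{2t}\,g'BUy}\le\e e^{t\bar\sigma^2|B'g|^2}
=\det(I-2t\bar\sigma^2BB')^{-1/2}\le e^{2t\bar\sigma^2}.
\]
A $1/2$-net of the unit sphere in the range of $\Pi_2$ gives $P(\|BU\Pi_2\|^2>4x)\le5^{(K+1)n}e^{-t(x-2\bar\sigma^2)}$. Since $t$ is proportional to $n$, the first claim follows. For the second, take $B=\Pi_1/\sqrt{(K+1)n}$.
\end{proof}

Put $u_i=\Pi_2U_i$. In the rest of the appendix $\Sigma_i$ denotes $\var(u_i)$, which leaves $V$ unchanged. Define
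\[
W_m=\sum_{i\le m}a_iu_i',\qquad W=W_N=A'U\Pi_2,\qquad
\varphi_i(B)=(a_i'Ba_i)\Sigma_i,\qquad \Phi_m=\sum_{i\le m}\varphi_i .
\]
As linear maps on matrices with the spectral norm, $\|\varphi_i\|\le\bar\sigma^2w_i$ and $\|\Phi_m\|\le\bar\sigma^2$.

\begin{lemma}\label{lem:clt}
The following statements hold uniformly in $m$. They remain true if $A$ is replaced by any non-random matrix with $A=A\Pi_2$, $\|A\|_F\le1$ and $\|A\|\le s$.
\begin{enumerate}[(i)]
\item For non-random $D$ and $l\ge1$, $\tr(DW_m^l)\prec s\|D\|_F$.
\item For non-random unit vectors $x,y$, non-random symmetric $B$ with $\|B\|\le1$, and $j,l\ge0$,
\[
(W_m^jx)'B(W_m^ly)=\ind\{j=l\}\,x'\Phi_m^j(B)y+O_\prec(s).
\]
\item Along any sequence on which $v_1,\ldots,v_J$ converge, the variables $\tr W^k-v_{k/2}$, $k\le J$, converge jointly to independent normals with mean zero and variances $k\lim v_k$.
\end{enumerate}
\end{lemma}

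\begin{proof}
We add the rows one at a time. At step $i$ write $H=W_{i-1}$, so that $W_i=H+a_iu_i'$ and $u_i$ is independent of $H$. Lemma~\ref{lem:norm} gives $\|H\|\prec1$. If a vector $y$ depends only on the earlier rows and $|y|\prec b$, then $u_i'y\prec b$ and $u_i'y$ has conditional mean zero. In particular,
\[
\xi_{i,c}:=u_i'H^ca_i\prec|a_i|.
\]

\emph{Part (i).} We use induction on $l$. For $c<l$ we have
\[
|DH^ca_i|\prec b_i:=|Da_i|+s\|D\|_F|a_i| .
\]
This is clear for $c=0$. For $c\ge1$, write $|DH^ca_i|^2=\sum_js_j(D)^2(y_j'H^ca_i)^2$ with $y_j$ the right singular vectors of $D$, and apply the induction hypothesis to each $y_j'H^ca_i$. Note that $\sum_ib_i^2\le4s^2\|D\|_F^2$.

The increment $\tr(DW_i^l)-\tr(DH^l)$ is a sum of boundedly many terms. Each is $u_i'H^{c'}DH^ca_i$, with $c<l$, times a possibly empty product of variables $\xi_{i,\cdot}$. The terms with an empty product are martingale differences of size $b_i$. The others are $O_\prec(b_i|a_i|)$. Both $(\sum_ib_i^2)^{1/2}$ and $\sum_ib_i|a_i|$ are at most $2s\|D\|_F$, which proves (i).

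\emph{Part (ii).} We use induction on $j+l$. If $j=0$ or $l=0$, the claim is trivial or follows from (i). Let $j,l\ge1$. Telescoping gives
\[
d_y:=W_i^ly-H^ly=\sum_{c<l}H^ca_i\,(u_i'W_i^{l-1-c}y)=\sum_{c<l}H^ca_i\,\{u_i'H^{l-1-c}y+O_\prec(|a_i|)\},
\]
and similarly for $d_x:=W_i^jx-H^jx$. The increment of the bilinear form is
\begin{equation}\label{eq:incr}
(H^jx)'Bd_y+d_x'B(H^ly)+d_x'Bd_y .
\end{equation}
By the induction hypothesis, for $c<l$,
\[
(H^jx)'BH^ca_i\prec g_i:=|x'\Phi_{i-1}^j(B)a_i|+s|a_i| .
\]
Since $j\ge1$, the matrix $\Phi_{i-1}^j(B)$ is a linear combination of the $\Sigma_e$ with coefficients bounded by $Cw_e$. By Jensen's inequality,
\[
\sum_i\{x'\Phi_{i-1}^j(B)a_i\}^2\le C\sum_ew_e\sum_i(x'\Sigma_ea_i)^2\le Cs^2 .
\]
So $\sum_ig_i^2\le Cs^2$. The first term of \eqref{eq:incr} is a martingale difference of size $g_i$ plus $O_\prec(g_i|a_i|)$. Its sum over $i$ is therefore $O_\prec(s)$. The second term is symmetric to it.

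The third term of \eqref{eq:incr} equals
\[
\sum_{b<j,\ c<l}(H^ba_i)'B(H^ca_i)\,(u_i'H^{j-1-b}x)(u_i'H^{l-1-c}y)+O_\prec(sw_i).
\]
We may replace the displayed sum by its conditional mean, at a total cost over $i$ of $O_\prec((\sum_iw_i^2)^{1/2})=O_\prec(s)$. The conditional mean is
\[
\sum_{b<j,\ c<l}(H^ba_i)'B(H^ca_i)\cdot(H^{j-1-b}x)'\Sigma_i(H^{l-1-c}y).
\]
Apply the induction hypothesis to both factors. Up to $O_\prec(sw_i)$, we obtain
\[
\ind\{j=l\}\sum_{b<j}x'\big(\Phi_{i-1}^{j-1-b}\varphi_i\Phi_{i-1}^b\big)(B)\,y
=\ind\{j=l\}\,x'\big(\Phi_i^j-\Phi_{i-1}^j\big)(B)\,y+O(w_i^2).
\]
Summing over $i\le m$ proves (ii).

\emph{Part (iii).} Expanding the power gives
\begin{equation}\label{eq:trinc}
\tr W_i^k-\tr H^k=k\,\xi_{i,k-1}+\frac k2\sum_{c+c'=k-2}\xi_{i,c}\xi_{i,c'}+O_\prec(sw_i).
\end{equation}
Let $\e_{i-1}$ denote expectation given the first $i-1$ rows. By (ii),
\[
\sum_i\e_{i-1}[\xi_{i,c}\xi_{i,c'}]=\ind\{c=c'\}\sum_i\ \sum_{i_1,\ldots,i_c<i}V_{ii_1}V_{i_1i_2}\cdots V_{i_ci}+O_\prec(s),
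\]
where the product is $V_{ii}$ if $c=0$. The sum runs over cycles whose first index is the unique largest one. Because $0\le V_{ij}\le\bar\sigma^2w_j$, cycles with a repeated index contribute $O(s^2)$ to $\tr V^{c+1}$. By cyclic symmetry the sum is $v_{c+1}/(c+1)+O(s^2)$. By Burkholder's inequality, $\sum_i\xi_{i,c}\xi_{i,c'}$ differs from the left side by $O_\prec(s)$.

The quadratic terms in \eqref{eq:trinc} therefore add up to $v_{k/2}+O_\prec(s)$. The linear terms form a vector martingale whose conditional covariance matrix is $\diag(kv_k)+O_\prec(s)$. The fourth moments of its increments sum to $O(s^2)$, so the martingale central limit theorem applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

\subsubsection{Auxiliary lemmas}

Write $L=X\beta+Z\cdot\delta$, $D=L-\hat L$, $\bar\Gamma=\Pi_1\Gamma\Pi_2$ and $\bar U=\Pi_1U\Pi_2$. Then $E=\bar\Gamma+\bar U+D$.

\begin{lemma}\label{lem:pre}
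$\|D\|_F=O_P(1)$.
\end{lemma}

\begin{proof}
Let $D_0=L-\hat L_0$. The definition of $\hat L_0$ gives $s_{R+1}(D_0+\bar\Gamma+\bar U)\le\|\bar U\|$, so $s_{2R+1}(D_0)\le2\|\bar U\|$. By Assumption~\ref{ass:X},
\[
\|D_0\|_F^2\le2Rs^2\|D_0\|_F^2+n\,s_{2R+1}(D_0)^2 .
\]
This inequality holds for every element of $\cL$, so it also shows that $\hat L_0$ exists for large $n$. By Lemma~\ref{lem:norm}, $\|D_0\|\le s\|D_0\|_F=O_P(\sqrt n)$. By \eqref{eq:pca}, the matrix $M=[\bar Y-\hat L_0]_R-\bar\Gamma$ has norm $O_P(\sqrt n)$, and its rank is at most $2R$. Now $D$ is the projection of $M-\bar U$ on $\cL$. For each element $B$ of an orthonormal basis of $\cL$, we have $|\langle B,M\rangle|\le2Rs\|M\|=O_P(1)$ and $\langle B,\bar U\rangle=\langle B,U\rangle=O_P(1)$.
\end{proof}

\begin{lemma}\label{lem:var}
For each fixed $k$, $\hat v_k-v_k=O_P(n^{-1/3})$.
\end{lemma}

\begin{proof}
Units with $w_i=0$ do not contribute, and we drop them. Put $b=\log^2n$ and $V^*_{ij}=\min\{(u_i'a_j)^2,bw_j\}$.

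Changing $u_i$ changes $\tr V^{*k}$ by at most $kb^kw_i$. By the Efron--Stein inequality, $\tr V^{*k}$ has standard deviation $O(b^ks)$. Cycles with a repeated index contribute $O(b^ks^2)$ to it. For the other cycles the expectation factorizes, and $0\le V_{ij}-\e V^*_{ij}\le Cw_je^{-b/C}$. Thus $\tr V^{*k}=v_k+O_P(b^ks)$.

The matrix $E_w$ is the sum of a matrix of rank at most $R+q$ and $\diag(|a_i|)(U\Pi_2+D)$. The latter has norm $O_P(1)$ by Lemmas~\ref{lem:norm} and~\ref{lem:pre}. Let $D_i'$ be the rows of $D$. By \eqref{eq:pca},
\[
\hat u_i=u_i+D_i+e_i,\qquad \sum_iw_i|e_i|^2=O_P(1),
\]
where all $e_i$ lie in one subspace of dimension at most $2(R+q)$. Let $\Pi_e$ be the projection on that subspace. We have $|\hat V_{ij}-V^*_{ij}|\le2\sqrt b\,|a_j|\,|(D_i+e_i)'a_j|$. For $k\ge2$, telescoping along each cycle gives
\[
|\hat v_k-\tr V^{*k}|\le kb^{k-1}\sum_{i,j}w_i|\hat V_{ij}-V^*_{ij}|\le2kb^ks\sum_iw_i|D_i+e_i|=O_P(b^ks).
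\]
For $k=1$,
\[
|\hat v_1-\tr V^*|\le2\sqrt b\,\Big\{s\|D\|_F+\Big(\sum_iw_i|e_i|^2\Big)^{1/2}\|A\Pi_e\|_F\Big\}=O_P(bs).\qedhere
\]
\end{proof}

Call $\tau$ \emph{good} if no singular value of $\bar\Gamma/\sqrt n$ lies in $[\tau^{1/2},\tau^{J+2}]$. Each singular value rules out an interval of values of $\nu$ of length at most $\log(2J+4)/\log\log n$. So $\tau$ is good with probability tending to one, uniformly in $\Gamma$. Also, $\tau\to\infty$ and $\tau=n^{o(1)}$, uniformly in $\nu$.

\begin{lemma}\label{lem:traces}
Fix $\varepsilon$ and $J$, and condition on a good $\tau$. Let $r$ be the number of singular values of $\bar\Gamma$ above $\tau\sqrt n$, and put $\hat h=\|X^\perp\|_F(\beta-\hat\beta_{\rm pre})/\hat\sigma$. Then $P(\hat r=r)\to1$. Moreover, there is a non-random $\theta\in\cC_{R-r}$ such that the total variation distance between the laws of
\[
(\hat p_1-\hat h,\hat p_2,\ldots,\hat p_J)\qquad\text{and}\qquad\big(m_k(\theta)+\sqrt k\,\zeta_k\big)_{k\le J}
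\]
tends to zero. Both limits are uniform over $\cP$ and over good $\tau$.
\end{lemma}

\begin{proof}
\emph{Removing the strong factors.} Write $\Gamma_s=[\bar\Gamma]_r$, $\Gamma_w=\bar\Gamma-\Gamma_s$ and $G=\Gamma_w+\bar U+D$, so that $E=\Gamma_s+G$. Since $\|\bar U+D\|=O_P(\sqrt n)$, we have $\hat r=r$ and $b:=\|G\|\le\tau\sqrt n$ with probability tending to one. We work on that event. Let $M_1,M_2$ be the projections off the column and row spaces of $\Gamma_s$, and define $\hat M_1,\hat M_2$ in the same way for $[E]_r$.

Suppose that $r\ge1$, and put $a=s_r(\Gamma_s)\ge\tau^{J+2}\sqrt n$. We have $\|\hat M_1E\|=s_{r+1}(E)\le b$, so $\|\hat M_1\Gamma_s\|\le2b$. Likewise $\|\Gamma_s\hat M_2\|\le2b$. Let $\Gamma_s^+$ be the Moore--Penrose inverse. Because $\hat M_1$ and $M_1$ have the same rank, $\|\hat M_1-M_1\|=\|\hat M_1\Gamma_s\Gamma_s^+\|\le2b/a$. The same bound holds for $\hat M_2-M_2$. Also $\|\hat M_1\Gamma_s\hat M_2\|=\|\hat M_1\Gamma_s\Gamma_s^+\Gamma_s\hat M_2\|\le4b^2/a$. Hence
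\[
E-[E]_r=\hat M_1E\hat M_2=M_1GM_2+\Delta,\qquad\rank(\Delta)\le5R,\qquad\|\Delta\|\le8b^2/a\le8\tau^{-J}\sqrt n .
\]
If $r=0$, the decomposition holds with $\Delta=0$. The nuclear norm of $A'\Delta$ is $O(\tau^{-J})$, and $\|A'M_1GM_2\|\le\kappa\tau$. Dropping $\Delta$ therefore changes each $S_k$ by $O(1/\tau)$. With $\tilde A=M_1AM_2$, we get
\[
S_k=\tr(Q+\tilde W+F)^k+o_P(1),\qquad Q=\tilde A'\Gamma_w,\quad\tilde W=\tilde A'U\Pi_2,\quad F=\tilde A'D .
\]
Here we used $\tilde A=\Pi_1\tilde A\Pi_2$. The matrix $\tilde A$ is non-random and satisfies the conditions of Lemma~\ref{lem:clt}. Since $\|\tilde A-A\|_F=O(s)$, replacing $A$ by $\tilde A$ changes each $v_k$ by $O(s)$.

\emph{Mixed terms.} The matrix $Q$ is non-random, with rank at most $R-r$ and $\|Q\|\le\kappa\tau$. Also $\|F\|_F=O_P(s)$. Let $k\ge2$ and expand the power into products. Apart from $Q^k$ and $\tilde W^k$, there are three kinds.
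\begin{enumerate}[(a)]
\item The product contains both $Q$ and $\tilde W$, and no $F$. Insert the singular value decomposition of $Q$. The trace becomes a bounded sum of products of terms $y'\tilde W^jx$, with $j\ge1$ in at least one term. It is $O_P(s\tau^k)$ by Lemma~\ref{lem:clt}(i).
\item The product contains $F$, and also either $Q$ or a second $F$. Bound these two factors in Frobenius norm and the others in spectral norm. The trace is $O_P(s\tau^k)$.
\item The trace is $\tr(F\tilde W^{k-1})$. Expand $D$ in a fixed orthonormal basis of $\cL$. By Lemmas~\ref{lem:clt}(i) and~\ref{lem:pre}, the trace is $O_P(s^2)$.
\end{enumerate}
All of these are $o_P(1)$. For $k=1$ we have $\tr F=\langle A,D\rangle+O_P(s)=\hat\sigma\hat h+o_P(1)$. Thus
\[
S_k=\ind\{k=1\}\hat\sigma\hat h+\tr Q^k+\tr\tilde W^k+o_P(1).
\]

\emph{Standardization.} Put $\sigma_*^2=(1+\varepsilon)\max_{k\le J}v_k^{1/k}$, which lies in $[\underline\sigma^2,2\bar\sigma^2]$. Let $\theta$ consist of the nonzero eigenvalues of $Q/\sigma_*$, padded with zeros. Lemma~\ref{lem:var} gives $\hat\sigma-\sigma_*=O_P(n^{-1/(3J)})$, while $|\tr Q^k|\le n^{o(1)}$. So $\hat\sigma^{-k}\tr Q^k=m_k(\theta)+o_P(1)$, and
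\[
\hat p_k-\ind\{k=1\}\hat h-m_k(\theta)=x_k+t_k\zeta_k',\qquad x_k=\sigma_*^{-k}(\tr\tilde W^k-v_{k/2})+o_P(1),
\]
where $t_k^2=k(1-\hat v_k/\hat\sigma^{2k})\ge\varepsilon/2$. The pair $(x,t)$ is independent of $\zeta'$.

Take any sequence of models and of good $\tau$, and pass to a subsequence on which the $v_k$ converge. By Lemma~\ref{lem:clt}(iii), the $x_k$ converge to independent centered normals. Each $t_k^2$ converges in probability to $k$ minus the limiting variance of $x_k$. The density of $(x_k+t_k\zeta_k')_{k\le J}$ at a given point is the expectation of a bounded continuous function of $(x,t)$. It therefore converges to the density of $N(0,\diag(1,\ldots,J))$. Scheff\'e's lemma completes the proof.
\end{proof}

The roots in Lemma~\ref{lem:traces} can be arbitrarily large. The next lemma shows that Step 5 moves them into the unit disc. Its proof uses an annihilating polynomial, as in Prony's method, and it needs no separation between the roots.

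\begin{lemma}\label{lem:roots}
Given $R$ and $\varepsilon$, there are integers $J_0$ and $J\ge J_0+2R$ with the following property. Let $R'\le R$ and $\theta\in\cC_{R'}$. Apply Step 5 with $\hat R=R'$ to $\hat p_k=m_k(\theta)+\sqrt k\,\zeta_k$. Then the law of $p^*$ is within $3\varepsilon$, in total variation, of a mixture of the laws $\Q_{0,\theta^*}$ with $\theta^*\in\cD_{R'}$.
\end{lemma}

\begin{proof}
Put $\rho=(1+\varepsilon/2)/(1+\varepsilon)$, and choose $J_0\ge1$ with $R^2\sum_{k>J_0}\rho^{2k}/k\le\varepsilon^2$. Consider the event that no root of $\theta$ or $\hat\theta$ has modulus in $(r_-,r_+)$ and that
\begin{equation}\label{eq:window}
|m_k(\theta)-m_k(\hat\theta)|\le J\qquad(J-2R<k\le J).
\end{equation}
The first condition fails with probability at most $\varepsilon$. The left side of \eqref{eq:window} is at most $1+2\sqrt J\max_{J-2R<k\le J}|\zeta_k|$. So for large $J$ the event has probability at least $1-2\varepsilon$. We work on this event.

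Among the $2R'$ roots of $\theta$ and $\hat\theta$, let $z_1,\ldots,z_d$ have modulus at most $r_-$ and let $y_1,\ldots,y_e$ have modulus at least $r_+$. We claim that for $k\le J_0$,
\begin{equation}\label{eq:outer}
\Big|\sum_{|\theta_r|>r_0}\theta_r^k-\sum_{|\hat\theta_r|>r_0}\hat\theta_r^k\Big|\le C(R,\varepsilon)\,Jr_0^{-J}.
\end{equation}
We may assume $e\ge1$. Define
\[
g(x)=\prod_{l\le d}(1-z_lx),\qquad\pi(x)=\prod_{l\le e}(x-1/y_l),\qquad f(x)=x^{J-k}/g(x).
\]
The function $f$ is analytic on $|x|<1/r_-$, and the zeros of $\pi$ lie in $|x|\le1/r_+$. Hence
\[
P(x)=\frac1{2\pi\mathrm i}\oint_{|t|=1/r_0}\frac{\pi(t)-\pi(x)}{t-x}\,\frac{f(t)}{\pi(t)}\,dt
\]
is a polynomial of degree less than $e$ that agrees with $f$ at the zeros of $\pi$. On the contour, $|g(t)|\ge(1-r_-/r_0)^{d}$ and $|\pi(t)|\ge(1/r_0-1/r_+)^{e}$. So the coefficients of $P$ are at most $C(R,\varepsilon)r_0^{-J}$ in modulus.

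The polynomial $z^Jg(1/z)P(1/z)$ involves only the powers in \eqref{eq:window}, and its coefficients satisfy a bound of the same form. It vanishes at each $z_l$ and equals $y_l^k$ at each $y_l$. Sum it over the roots of $\theta$, subtract its sum over the roots of $\hat\theta$, and use \eqref{eq:window}. This proves \eqref{eq:outer}.

Let $\theta^*$ consist of the numbers $\theta_r/(1+\varepsilon)$ with $|\theta_r|<r_0$, padded with zeros. Its roots have modulus at most $\rho$. The pair $(\hat\theta,r_0)$ determines the event above and is independent of $\zeta_1,\ldots,\zeta_{J_0}$. Given this pair, the $p_k^*$ are independent normals with variances $k$. For $k\le J_0$ their means differ from $m_k(\theta^*)$ by at most the bound in \eqref{eq:outer}. For $k>J_0$ they differ by at most $R\rho^k$. The finitely many possible values of $r_0$ all exceed one. So for large $J$, the Mahalanobis distance from $\Q_{0,\theta^*}$ is at most $2\varepsilon$. The total variation distance is at most half of this.
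\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:upper}}

Fix $\varepsilon$. We have
\[
(\hat\beta^*-\beta)/\widehat\se=p_1^*-\hat h/(1+\varepsilon).
\]
This is the first output of Step 5 when its input $\hat p_1$ is replaced by $\hat p_1-\hat h$, and the other outputs are not affected by that replacement. Apply Lemma~\ref{lem:traces} and then Lemma~\ref{lem:roots} with $R'=R-r$, and average over $\tau$. The distance in part (i) is then at most $3\varepsilon+o(1)$, uniformly over $\cP$. By Lemma~\ref{lem:var}, $P(|\hat\sigma/\sigma_*-1|>\varepsilon)\to0$ uniformly as well. A diagonal argument shows that both quantities tend to zero if $\varepsilon_n\to0$ slowly enough.

For part (ii), note that $0\le V_{ij}\le\sigma^2w_j$ on $\cP_\sigma$. So $v_k\le\sigma^{2k}$ and $\sigma_*^2\le(1+\varepsilon)\sigma^2$. If the $\Sigma_i$ are proportional, then $V$ has rank one. In that case $v_k=v_1^k$ and $\sigma_*^2=(1+\varepsilon)v_1$. \qed

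\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Rescale so that $\sigma=1$. In this section $W=A'Y\Pi_2$, so that $\tr W^k=\tr(A'Y)^k$ and $W^kA'=(A'Y)^kA'$. Under $P_{0,0}$ every $v_k$ equals one, and Lemma~\ref{lem:clt}(iii) gives the convergence of the $\zeta_{n,k}$. Constants may now depend on $h$ and $\theta$. Until Step 5 we take $h=0$.

\medskip\noindent\emph{Step 1: the mixture.}
Let $\Theta$ be a real normal $R\times R$ matrix with eigenvalues $\theta_r$, built from scalars and scaled $2\times2$ rotations. Then $\|\Theta\|<1$. The matrix $G_0=\sum_{k\ge0}(\Theta')^k\Theta^k$ satisfies $G_0=I+\Theta'G_0\Theta$. For $\mu\in\mathbb R^{N\times R}$ define
\[
g=A'\mu\Theta,\qquad G=\mu'AA'\mu,\qquad B=(I+g'g)^{1/2}=(I+\Theta'G\Theta)^{1/2},\qquad\Sigma=(I+gg')^{-1}.
\]
Let $\cN$ be a small fixed neighborhood of $G_0$ in the symmetric matrices, chosen in Step 2. Draw $\mu$ from the density
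\[
c_n^{-1}\,\ind\{G\in\cN\}\,(\det B)^{-N}\phi(\mu B^{-1}),
\]
where $c_n$ is the normalizing constant. Given $\mu$, let $Y=\Gamma+U$ with $\Gamma=\mu g'\Sigma$ and with independent rows $U_i\sim N(0,\Sigma)$. We have $\rank(\Gamma)\le R$, $\Sigma\preceq I$ and $v_1\ge1-Rs^2$. So this model lies in $\cP_\sigma$ for large $n$. Let $P_{0,\theta}$ be the marginal law of $Y$.

Bayes' formula for normal laws, applied to each row, gives the identity
\[
(\det B)^{-N}\phi(\mu B^{-1})\cdot(\text{density of $Y$ given $\mu$})=\phi(Y)\,\phi(\mu-Yg).
\]
It holds for every matrix $g$, and hence for $g=A'\mu\Theta$. Put $D_n(z)=\det(I-zA'Y)$. The linear map $\mu\mapsto\mu-YA'\mu\Theta$ has determinant $\prod_rD_n(\theta_r)$, which is nonzero for almost every $Y$. Integrating over $\mu$ gives
\begin{equation}\label{eq:exact}
L_\theta(Y):=\frac{dP_{0,\theta}}{dP_{0,0}}=\frac{\Pr(G\in\cN\mid Y)}{c_n\prod_r|D_n(\theta_r)|}.
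\end{equation}
In the numerator, $\mu$ is the solution of $\mu-YA'\mu\Theta=\xi$, where $\xi$ is a standard normal $N\times R$ matrix independent of $Y$.

\medskip\noindent\emph{Step 2: the normalizing constant.}
Regard $B$ as a function of $G$, and put
\[
\mathsf H(G)=B^{-1}GB^{-1}=I+B^{-1}(G-I-\Theta'G\Theta)B^{-1}.
\]
Then $\mathsf H(G_0)=I$, and the derivative $dG\mapsto B^{-1}(dG-\Theta'dG\,\Theta)B^{-1}$ at $G_0$ is invertible. Choose $\cN$ so that $\mathsf H$ is a diffeomorphism from $\cN$ onto a neighborhood of $I$. The map $\mu\mapsto\lambda=\mu B^{-1}$ satisfies $\lambda'AA'\lambda=\mathsf H(G)$. It is a bijection from $\{G\in\cN\}$ onto $\{\lambda'AA'\lambda\in\mathsf H(\cN)\}$, because $\lambda$ determines first $G$ and then $\mu=\lambda B$.

Its differential is $d\lambda=(d\mu-\mu B^{-1}dB)B^{-1}$, where $dB$ depends on $d\mu$ only through $dG$. By Sylvester's determinant identity the Jacobian is $(\det B)^{-N}j(G)$, where $j(G)$ is the determinant of the map
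\[
dG\mapsto dG-GB^{-1}dB-dB\,B^{-1}G
\]
on symmetric $R\times R$ matrices. The function $j$ is continuous and does not depend on $n$. At $G=G_0=B^2$ the map is $dG\mapsto dG-d(B^2)=dG-\Theta'dG\,\Theta$. So $j(G_0)=\prod_{r\le r'}(1-\theta_r\theta_{r'})>0$. Shrink $\cN$ so that $j$ is bounded away from zero on it.

For a standard normal $\lambda$, the matrix $H_n=\lambda'AA'\lambda$ has mean $I$ and entries of variance $O(s^2)$. Therefore
\begin{equation}\label{eq:cn}
c_n=\e\Big[\frac{\ind\{H_n\in\mathsf H(\cN)\}}{j(\mathsf H^{-1}(H_n))}\Big]\to\prod_{r\le r'}\frac1{1-\theta_r\theta_{r'}}
=\exp\Big\{\sum_{k\ge1}\frac{m_k(\theta)^2+m_{2k}(\theta)}{2k}\Big\}.
\end{equation}

\medskip\noindent\emph{Step 3: the determinant.}
This step follows Bordenave, Chafa\"i and Garc\'ia-Zelada (2022). From here on, $Y\sim P_{0,0}$. By the Cauchy--Binet formula,
\[
D_n(z)=\sum_k(-z)^ke_k,\qquad e_k=\sum_{|I|=|I'|=k}\det A_{II'}\det Y_{II'}.
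\]
Distinct minors of $Y$ are uncorrelated, and those of order $k$ have variance $k!$. Hence
\[
\e e_k^2=k!\sum_{I,I'}(\det A_{II'})^2=k!\sum_{j_1<\cdots<j_k}s_{j_1}(A)^2\cdots s_{j_k}(A)^2\le1 .
\]
So the tails of the series for $D_n$ are small uniformly in $n$, on every disc $|z|\le\rho<1$. By Newton's identities, each $e_k$ is a fixed polynomial in $\zeta_{n,1},\ldots,\zeta_{n,k}$. It follows that, jointly with the $\zeta_{n,k}$ and uniformly on compact subsets of the unit disc,
\begin{equation}\label{eq:Dlimit}
D_n(z)\ \xrightarrow{d}\ \exp\Big\{-\sum_{k\ge1}\frac{z^k}k\big(\sqrt k\,\zeta_k+\ind\{k\text{ even}\}\big)\Big\}.
\end{equation}
The limit has no zeros in the disc.

\medskip\noindent\emph{Step 4: the truncation has no effect.}
Fix $\rho$ with $\|\Theta\|<\rho<1$. Let $\nabla$ denote the $N\times T$ matrix of derivatives with respect to $Y$. Differentiating the determinant gives
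\[
(I-zA'Y)^{-1}A'=D_n(z)^{-1}\sum_{k\ge1}(-z)^{k-1}(\nabla e_k)' .
\]
Since $e_k$ is multilinear and homogeneous of degree $k$, we have $\e\|\nabla e_k\|_F^2=k\,\e e_k^2\le k$. By \eqref{eq:Dlimit}, $\max_{|z|\le\rho}|D_n(z)|^{-1}=O_P(1)$. So with probability tending to one the left side is analytic on $|z|\le\rho$, and its Frobenius norm there is $O_P(1)$. Cauchy's estimates give
\[
\sup_k\rho^k\|W^kA'\|_F=O_P(1).
\]
On the same event, the solution $\mu$ in \eqref{eq:exact} satisfies $A'\mu=\sum_{k\ge0}W^kA'\xi\,\Theta^k$. The tail of this series beyond the $m$th term has Frobenius norm $O_P((\|\Theta\|/\rho)^m)$, uniformly in $m$.

For fixed $j$ and $k$, we have $\|A(W^j)'W^kA'\|_F=O_P(s)$. Taking the mean and variance over $\xi$, and then using Lemma~\ref{lem:clt}(ii) with $\Phi_N(\Pi_2)=\Pi_2$, we find
\[
\xi'A(W^j)'W^kA'\xi=\sum_i(W^ja_i)'(W^ka_i)\,I+O_P(s)=\ind\{j=k\}\,I+O_P(s).
\]
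Hence $G\to G_0$ in probability, and the numerator of \eqref{eq:exact} tends to one in probability.

Combine this with \eqref{eq:cn} and \eqref{eq:Dlimit}. The terms $m_{2k}(\theta)/(2k)$ cancel, and jointly with the $\zeta_{n,k}$,
\[
\log L_\theta(Y)\ \xrightarrow{d}\ \sum_{k\ge1}\Big(\frac{m_k(\theta)\zeta_k}{\sqrt k}-\frac{m_k(\theta)^2}{2k}\Big).
\]
So $\Delta_{n,m}$ converges in distribution to the tail of this series. This proves \eqref{eq:lan} for $h=0$.

\medskip\noindent\emph{Step 5: the shift.}
Set $\beta=h\,\se_0$, and choose $\delta$ so that $X\beta+Z\cdot\delta=\beta X^\perp=hA$. Let $P_{h,\theta}$ be $P_{0,\theta}$ shifted by $hA$. Then
\[
\frac{dP_{h,\theta}}{dP_{0,0}}=\exp(h\zeta_{n,1}-h^2/2)\,L_\theta(Y-hA).
\]
By Cauchy--Schwarz, $P_{0,0}(Y-hA\in\mathcal E)\le e^{h^2/2}P_{0,0}(Y\in\mathcal E)^{1/2}$ for every Borel set $\mathcal E$. So the expansion of $\log L_\theta$ remains valid at $Y-hA$.

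Replacing $Y$ by $Y-hA$ adds $F=-hA'A$ to $W$, where $\|F\|_F\le|h|s$. This lowers $\zeta_{n,1}$ by $h$. It changes every other $\zeta_{n,k}$ by $o_P(1)$, as in cases (b) and (c) of the proof of Lemma~\ref{lem:traces}. Finally,
\[
h\zeta_{n,1}-h^2/2+m_1(\theta)(\zeta_{n,1}-h)-m_1(\theta)^2/2=b_1\zeta_{n,1}-b_1^2/2,
\]
which gives \eqref{eq:lan}. The limiting likelihood ratio is $d\Q_{h,\theta}/d\Q_{0,0}$, and it has mean one. Contiguity follows from Le Cam's first lemma. \qed

\subsection{Proofs of Theorems~\ref{thm:minimax} and~\ref{thm:strong}}

\emph{Upper bounds.} Put $x=(\hat\beta^*-\beta)/\widehat\se$ and $h=\omega-x$. The estimator \eqref{eq:est} satisfies
\[
(\hat\beta-\beta)/\widehat\se=\psi_{\hat R}(h+x,p_2^*,p_3^*,\ldots)-h .
\]
By Theorem~\ref{thm:upper}(i), we may replace $(\hat R,x,p_2^*,\ldots)$ by $(r,p_1,p_2,\ldots)$ at a cost of $o(1)$ in total variation. At a further cost of $\e|p_1|/(2n)\le(R+1)/(2n)$, we may take $h$ to be uniform on $[-n,n]$ and independent of $(r,\theta,p)$. Given $(r,\theta,h)$, the argument of $\psi_r$ then has law $\Q_{h,\theta}$. Neither cost depends on the rules, so the rules may vary with $n$.

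For Theorem~\ref{thm:minimax}(ii), choose $\psi_r$ with coverage at least $1-\alpha$ at half-length $\chi_r(\alpha)+1/n$. For the upper bound in part (i), choose every $\psi_r$ with maximal risk at most $\mathcal R_R(\ell)+1/n$. Then use Theorem~\ref{thm:upper}(ii), the monotonicity of $\ell$, and the fact that $\sup_x|\ell((1+\eta)x)-\ell(x)|\to0$ as $\eta\to0$.

\emph{Lower bounds.} Let $\tilde\beta$ be any sequence of estimators, and regard $T_n=\tilde\beta/\se_0$ as an element of $[-\infty,\infty]$. Every subsequence has a further subsequence along which $(T_n,\zeta_{n,1},\zeta_{n,2},\ldots)$ converges in law under $P_{0,0}$. Call the limit $(T_\infty,\zeta)$. Let $\psi$ be the randomized rule that draws from the conditional law of $T_\infty$ given $p=(\sqrt k\,\zeta_k)_k$. By \eqref{eq:lan} and Le Cam's third lemma, for every $(h,\theta)$ the law of $T_n$ under $P_{h,\theta}$ converges to the law of $\psi(p)$ under $\Q_{h,\theta}$. Replacing infinite values of $\psi$ by zero neither raises its risk nor lowers its coverage.

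Each $P_{h,\theta}$ is a mixture of members of $\cP_\sigma$ with $\beta=h\,\se_0$. So the limit inferior of the maximal risk along the subsequence is at least $\sup_{h,\theta}\e_{h,\theta}\ell(\psi-h)\ge\mathcal R_R(\ell)$. This completes part (i).

For part (iii), let $\tilde\beta$ be the midpoint of the CI, or zero if the CI is empty or unbounded. By contiguity, the length bound holds with probability approaching one under every $P_{h,\theta}$. Hence $\liminf P_{h,\theta}(|T_n-h|\le c)\ge1-\alpha$. The portmanteau theorem gives $\Q_{h,\theta}(|\psi-h|\le c)\ge1-\alpha$ for all $(h,\theta)$. So $c\ge\chi_R(\alpha)$.

\emph{Strong factors.} The first claim of Theorem~\ref{thm:strong} follows from Weyl's inequality, because $\|E-\bar\Gamma\|=O_P(\sqrt n)$ and $\tau=n^{o(1)}$. For the second, apply the given CI to $Y+\Gamma^*$. The result is a CI that is valid when $\rank(\Gamma)\le R-R_s$. Now use Theorem~\ref{thm:minimax}(iii) with $R-R_s$ in place of $R$. \qed

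\subsection{Proof of Theorem~\ref{thm:values}}

\emph{A two-point bound.} Write $z=z_{1-\alpha}$. For $\theta,\theta'\in\cD_R$, put
\[
d=m_1(\theta)-m_1(\theta'),\qquad\Delta^2=\sum_{k\ge2}\{m_k(\theta)-m_k(\theta')\}^2/k .
\]
Suppose that $\psi\pm c$ has coverage at least $1-\alpha$, and let $h>2c$. The event $|\psi|\le c$ has probability at least $1-\alpha$ under $\Q_{0,\theta}$ and at most $\alpha$ under $\Q_{h,\theta'}$. The Neyman--Pearson lemma then requires $(h-d)^2+\Delta^2\ge4z^2$. This holds for every $h>2c$, so
\begin{equation}\label{eq:two}
\chi_R(\alpha)\ge\tfrac12\big(d+\sqrt{4z^2-\Delta^2}\big)\qquad\text{whenever }\Delta<2z .
\end{equation}

\emph{Part (i).} Put $m=\artanh(0.8)-0.8=\log3-0.8=0.29861\ldots$ The roots $\pm\theta_0$ give $d=2\theta_0$ and $\Delta^2=4m$. By \eqref{eq:two},
\[
\chi_1(0.05)\ge\theta_0+(z_{0.95}^2-m)^{1/2}>0.894+1.551>2.44 .
\]
For the upper bound, note that a single root is real. The stated $f$ is odd and is concave on $[0,1]$, with $f'(\theta_0)=0$ and $f(1)>0$. By \eqref{eq:linear}, the absolute bias is at most $f(\theta_0)=\theta_0-9m/(16\theta_0)<0.707$. The variance is $1+81m/(256\theta_0^2)<1.058^2$. With $\Phi$ the normal distribution function, the non-coverage probability at half-length $2.47$ is at most
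\[
\Phi\Big(-\frac{2.47-0.707}{1.058}\Big)+\Phi\Big(-\frac{2.47+0.707}{1.058}\Big)<\Phi(-1.666)+\Phi(-3)<0.0479+0.0014<0.05 .
\]

\emph{Part (ii).} On the unit disc, $|\operatorname{Re}\arctan x|<\pi/4$. The stated rule therefore has absolute bias at most $\pi(R+1)/4$. Its variance is $\rho^{-2}\artanh(\rho^2)=O(\log R)$. Hence $\chi_R(\alpha)\le\pi R/4+O(\sqrt{\log R})$.

For the lower bound, fix $\eta>0$ and $\rho<1$. Consider the smooth positive densities on the circle
\[
g_\pm(x)=\frac{\sqrt{\cos^2x+\eta}\pm\cos x}{c_\eta},\qquad c_\eta=\int_{-\pi}^\pi\sqrt{\cos^2x+\eta}\,dx .
\]
The integral $\int_{-\pi}^\pi e^{\mathrm ikx}(g_+-g_-)\,dx$ equals $2\pi/c_\eta$ for $k=1$ and vanishes for $k\ge2$. Let $x_\pm(u)$ be the inverse of $x\mapsto\int_0^xg_\pm$. It is smooth and odd, and $x_\pm(u+1)=x_\pm(u)+2\pi$. So the points
\[
\theta_r^\pm=\rho\exp\{\mathrm i\,x_\pm(r/R)\},\qquad r=1,\ldots,R,
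\]
define two elements of $\cD_R$. Apply the trapezoidal rule to the periodic function $u\mapsto\exp\{\mathrm ik\,x_\pm(u)\}$, whose second derivative is at most $C_\eta k^2$ in modulus. This gives
\[
\Big|m_k(\theta^\pm)-R\rho^k\int_{-\pi}^\pi e^{\mathrm ikx}g_\pm(x)\,dx\Big|\le C_\eta k^2\rho^k/R .
\]
As $R\to\infty$, we get $\Delta\to0$ and $d=2\pi\rho R/c_\eta+o(1)$. By \eqref{eq:two}, $\liminf_R\chi_R(\alpha)/R\ge\pi\rho/c_\eta$. Finally let $\rho\to1$ and $\eta\to0$, so that $c_\eta\to4$. \qed

\end{document}
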